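\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\sD}{\mathscr{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Quantum trees of infinite cone type]{Absolutely continuous spectrum for quantum trees of infinite cone type}
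\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider quantum trees and Jacobi matrices obtained by lifting arbitrary bounded data from an infinite graph to its universal cover. If the graph has subexponential growth and a cycle near every vertex, there is no singular continuous spectrum, and the spectral measure of each vertex has a locally bounded density outside a discrete set. No periodicity, independence or smallness of the data is needed. For regular graphs with short odd cycles, the density is bounded uniformly in the data. As applications, quasi-periodic potentials on the Bethe lattice, and random potentials lifted from $\Z^d$, give purely absolutely continuous spectrum at every coupling strength.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that a quantum tree with enough symmetries has absolutely continuous (AC) spectrum, however irregular and however large its coefficients are.

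The classical source of AC spectrum on trees is periodicity. Keller, Lenz and Warzel \cite{KLW2} found bands of AC spectrum on a class of trees with finitely many cone types. Avni, Breuer and Simon \cite{ABS} excluded singular continuous spectrum for Jacobi matrices lifted from a finite graph to its universal cover. Anantharaman, Ingremeau, Sabri and Winn \cite{AISW} did so for quantum trees of finite cone type, and in particular for universal covers of compact quantum graphs. Each of these proofs rests on a \emph{finite} system of equations for the Green's functions. The eigenvalues of periodic trees were described by Aomoto \cite{Aom}; see also \cite{BGM,Sal} and, for quantum trees, \cite{BL}.

Outside the periodic class, most results rely on smallness or on independence. AC spectrum survives weak random perturbations \cite{Klein,ASW,KLW,AISW}. For independent potentials on the Bethe lattice one can go beyond the perturbative regime \cite{AW}; we refer to \cite{JL} for a recent account, and to the preprint \cite{OAI} for weak disorder on $\Z^d$. Some restriction is unavoidable. Strong independent disorder localizes all states, on $\Z^d$ as well as on trees \cite{AM}, and aperiodic radial quantum trees typically have singular spectrum \cite{BF}. For general ergodic operators on the Bethe lattice, as considered in \cite{HM}, little seems to be known about the spectral type.

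Here we keep the covering structure but drop the finiteness. We place arbitrary bounded data on an infinite graph such as $\Z^2$ and lift them to the universal cover. The resulting tree has infinitely many cone types, and the operator on the base graph may be completely localized. We prove that the lifted operator never has singular continuous spectrum, and that its Green's function obeys pointwise bounds up to the real axis. Eigenvalues require exact coincidences between finite pieces of the graph, and can be excluded for random and quasi-periodic data of any strength. To the best of our knowledge, these are the first results of this kind for general aperiodic data. The proof is elementary and uses no algebraicity, even when the base graph is finite.

\subsection{Some definitions}

\subsubsection{Graphs}
Let $G=(V,E)$ be a connected graph, finite or infinite, without loops or multiple edges. For $A\subseteq V$, let $e(A)$ be the number of edges with both ends in $A$, and let $\partial A$ be the set of vertices outside $A$ with a neighbour in $A$. We say that $A$ is connected, is a tree, or contains a cycle, when this is true of the subgraph induced on $A$. We write $B(A,R)$ for the set of vertices at combinatorial distance at most $R$ from $A$, and put
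\[
\beta(R)=\sup_{x\in V}|B(x,R)|\,.
\]
The universal cover of $G$ is denoted by $\T$.

\subsubsection{Operators}
We treat two kinds of operators together.

In the \emph{quantum case}, each edge $e$ of $G$ has a length $L_e$ and a real measurable potential $W_e$, and each vertex has a real coupling constant $\alpha_x$. Lifting these data turns $\T$ into a metric tree $\cT$. We let $\cH$ be the self-adjoint operator on $L^2(\cT)$ with quadratic form
\[
\int_{\cT}\big(|f'|^2+W|f|^2\big)+\sum_{x\in\T}\alpha_x|f(x)|^2\,,
\]
defined on the continuous functions with $f,f'\in L^2(\cT)$. Thus $\cH f=-f''+Wf$ on the edges, and the outgoing derivatives of $f$ at a vertex $x$ add up to $\alpha_xf(x)$.

On an edge oriented from $x$ to $y$, let $C_z,S_z$ solve $-f''+Wf=zf$ with $C_z(0)=S_z'(0)=1$ and $C_z'(0)=S_z(0)=0$. The number $S_z(L_{xy})$ does not depend on the orientation. The \emph{Dirichlet set} is the countable set
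\[
\sD=\bigcup_{e\in E}\{\lambda\in\R: S_\lambda(L_e)=0\}\,.
\]

In the \emph{combinatorial case}, each edge has a weight $a_{xy}=a_{yx}>0$ and each vertex a real potential $\alpha_x$. We lift these data and let $\cH$ act on $\ell^2(\T)$ by
\[
(\cH f)(x)=\sum_{y\sim x}a_{xy}f(y)+\alpha_xf(x)\,.
\]
In this case we set $\sD=\emptyset$.

\subsubsection{Green's functions}
In both cases, evaluation at a vertex $x$ is a continuous functional $\delta_x$ on the form domain. For $z$ in the upper half-plane $\C^+$ we may therefore define
\[
u_x=(\cH-z)^{-1}\delta_x\,,\qquad G^z(x,x)=u_x(x)=\int_\R\frac{\dd\mu_x(\lambda)}{\lambda-z}\,.
\]
The positive measure $\mu_x$ is the \emph{spectral measure of $x$}. Deck transformations commute with $\cH$, so $G^z(x,x)$ and $\mu_x$ depend only on the image of $x$ in $G$. We regard all such invariant quantities as functions on $G$.

\subsection{Trees covering an infinite graph}

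We make the following assumptions.

\begin{itemize}
\item[\textbf{(C0)}] All degrees are at most $D$. For some $K\ge1$, the lengths $L_e$ or the weights $a_{xy}$ lie in $[K^{-1},K]$, and $|\alpha_x|,|W_e|\le K$.
\item[\textbf{(C1)}] There is $\ell\ge 1$ such that every ball of radius $\ell$ in $G$ contains two distinct cycles.
\item[\textbf{(C2)}] $G$ has subexponential growth: $\liminf_{R\to\infty}|B(x,R)|^{1/R}=1$ for all $x\in V$.
\end{itemize}

For an infinite graph, \textbf{(C1)} holds as soon as all balls of some fixed radius contain a cycle. For a finite graph, \textbf{(C2)} is automatic and \textbf{(C1)} says that $|E|>|V|$. This includes the universal covers studied in \cite{AISW}.

\begin{thm}\label{thm:det}
Assume \emph{\textbf{(C0)}}, \emph{\textbf{(C1)}} and \emph{\textbf{(C2)}}. Then $\cH$ has no singular continuous spectrum.

More precisely, for every vertex $x$ there is a set $\fP_x\subset\R$ without accumulation points, finite in the combinatorial case, with the following property. For each bounded interval $I$ there are $C,N<\infty$ such that
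\begin{equation}\label{e:main}
\Im G^z(x,x)\le C\big(1+\dist(z,\fP_x)^{-N}\big)\qquad\text{for all }z\in I+\ii(0,1]\,.
\end{equation}
In particular, $\mu_x$ is absolutely continuous on $\R\setminus\fP_x$, with a locally bounded density. This density is not identically zero.
\end{thm}

The set $\fP_x$ consists of Dirichlet eigenvalues of finitely many small subtrees near $x$. For finite $G$, the last assertion confirms, in the case of universal covers, the expectation expressed in \cite[Remark 1.5]{AISW}.

On regular graphs the exceptional energies can often be removed, and the bound becomes uniform. Consider the condition
\begin{itemize}
\item[\textbf{(C3)}] $G$ is $D$-regular with $D\ge3$, $\beta(R)^{1/R}\to1$, and there is $\ell\ge 1$ such that every ball of radius $\ell$ contains a cycle of odd length.
\end{itemize}
An example is the triangular lattice, which is covered by the $6$-regular tree.

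\begin{thm}\label{thm:unif}
Assume \emph{\textbf{(C0)}} and \emph{\textbf{(C3)}}. In the combinatorial case there is a constant $C$, depending only on $G$ and $K$, such that
\begin{equation}\label{e:unif}
\Im G^z(x,x)\le C\qquad\text{for all }x\in\T\text{ and }z\in\C^+\,.
\end{equation}
In the quantum case, let $I$ be a bounded interval and $\delta>0$. The same bound holds, with $C=C(G,K,I,\delta)$, for those $z\in I+\ii(0,1]$ such that $|S_z(L_e)|\ge\delta$ for all $e$.
\end{thm}

\begin{rem}
In the combinatorial case, \eqref{e:unif} says that every $\mu_x$ has density at most $C/\pi$. So the spectrum is purely AC and has Lebesgue measure at least $\pi/C$, whatever the data. For periodic data this bounds the total bandwidth from below independently of the period. By Plancherel's theorem, we also get
\[
\int_\R|(\ee^{-\ii t\cH}\psi)(x)|^2\,\dd t\le2C\|\psi\|^2\qquad\text{for all }\psi\text{ and }x\,.
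\]
\end{rem}

\subsection{Random and quasi-periodic data of arbitrary strength}

Fix the lengths and edge potentials, or the weights, in any way allowed by \textbf{(C0)}, and let the $\alpha_x$ be random.
\begin{itemize}
\item[\textbf{(P0)}] The variables $(\alpha_x)_{x\in V}$ are independent, take values in $[-K,K]$, and have no atoms.
\end{itemize}

\begin{thm}\label{thm:random}
Assume \emph{\textbf{(C0)}}, \emph{\textbf{(C1)}}, \emph{\textbf{(C2)}} and \emph{\textbf{(P0)}}. Almost surely, the spectrum of $\cH$ is purely absolutely continuous in $\R\setminus\sD$.
\end{thm}

Let us now take $G=\Z^d$ with $d\ge2$. Then $\T$ is the Bethe lattice of degree $2d$, that is, the Cayley graph of the free group of rank $d$. A lifted potential is one that factors through the abelianization.

\begin{thm}\label{thm:bethe}
Let $\cH$ be the adjacency operator of this Bethe lattice plus the lift of a potential $(\alpha_n)_{n\in\Z^d}$.
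\begin{enumerate}[\rm (i)]
\item Suppose that $\alpha_n=f(\theta+n_1\omega_1+\dots+n_d\omega_d)$, where $f$ is a nonconstant continuous real function on $\R^m/\Z^m$ and $\omega_1,\dots,\omega_d$ generate a dense subgroup. Then the spectrum is purely absolutely continuous for every $\theta$, and the densities of the $\mu_x$ are bounded uniformly in $x$ and $\theta$.
\item Suppose that the $\alpha_n$ are independent, identically distributed, bounded and not almost surely constant. Then almost surely the spectrum is purely absolutely continuous, and each $\mu_x$ has a bounded density.
\end{enumerate}
\end{thm}

Part (i) applies to $f(t)=2\lambda\cos2\pi t$ for every $\lambda\neq0$, so this almost Mathieu operator on the Bethe lattice has no localized phase. Part (ii) includes Bernoulli potentials. It also includes large disorder with a bounded density, for which the operator on $\Z^d$ has pure point spectrum \cite{AM}.

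\begin{rem}
We should be clear about what is not proved. Our disorder is invariant under the deck group, so the theorems do not concern potentials which are independent at all vertices of the tree. They do not assert that the spectrum is a locally finite union of bands, and they do not give the lower bounds on the Weyl--Titchmarsh functions obtained in \cite{AISW}. The growth assumption cannot be removed from Theorem~\ref{thm:unif} (see \S\ref{sec:examples}). We do not know whether it is needed to exclude singular continuous spectrum.
\end{rem}

The idea of the proof is that large values of $\Im G^z(x,x)$ must spread over $G$. We record how the $L^2$ mass of $u_x$ is shared among the branches issuing from $x$. Each vertex has at most one unit to distribute. If $\Im G^z$ is large on a set $A$, each edge of $A$ and each vertex of $\partial A$ accounts for almost a full unit. So $\Im G^z$ must remain large on about $e(A)+|\partial A|$ vertices near $A$. The cycles of $G$ make this number exceed $|A|$ by a fixed factor, and iteration contradicts \textbf{(C2)}.

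For a forest $A$, the quantity $|A|-e(A)-|\partial A|$ is the index with which Aomoto \cite{Aom} measures an eigenvalue of a periodic tree; see also \cite{BGM,Sal,BL}. What is new here is an inequality of this type at nonreal energies, which is local and can be iterated. Comparing vertices with edges by cutting the tree into halves is also reminiscent of Linnell's work on free groups \cite{Lin}.

\section{Green's functions and their mass on half-trees}\label{sec:green}

In this section $z=\lambda+\ii\eta$ is fixed, with $0<\eta\le1$. We write
\[
g(x)=\Im G^z(x,x)\,,\qquad U_x=\sqrt\eta\,u_x\,,\qquad \hat u_x=u_x/\|u_x\|\,.
\]
Testing the equation $(\cH-z)u_x=\delta_x$ against $u_x$ and taking imaginary parts gives
\begin{equation}\label{e:ward}
\|U_x\|^2=g(x)>0\,.
\end{equation}

In the quantum case, $S_z(L_e)\neq0$ because $z$ is not real. For $x\sim y$ we set
\[
a_{xy}=-\frac1{S_z(L_{xy})}\,,\qquad v_x=\alpha_x+\sum_{y\sim x}\frac{C_z(L_{xy})}{S_z(L_{xy})}\,.
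\]
Let $\varphi_x$ be the function supported on the edges at $x$ which solves $-f''+Wf=zf$ on each of them, equals $1$ at $x$, and vanishes at the neighbours of $x$. In the combinatorial case, $a_{xy}$ is the given weight, $v_x=\alpha_x-z$ and $\varphi_x=\delta_x$.

In both cases $(\cH-z)\varphi_w=v_w\delta_w+\sum_{x\sim w}a_{wx}\delta_x$ in the sense of forms; for quantum trees this is an integration by parts. Applying the resolvent, we obtain an identity between vectors:
\begin{equation}\label{e:star}
v_wU_w+\sum_{x\sim w}a_{wx}U_x=\sqrt\eta\,\varphi_w\,.
\end{equation}

The next lemma says that neighbouring Green's functions are almost parallel when both are large. It is a quantitative relative of Kac's theorem on the simplicity of the singular spectrum on the line, for which see \cite{SW}.

\begin{lem}\label{lem:angle}
Let $x\sim y$ in $\T$, and define $\vartheta\in[0,\pi/2]$ by $\cos\vartheta=|\langle\hat u_x,\hat u_y\rangle|$. Then
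\[
\sin^2\vartheta\le\frac1{|a_{xy}|\sqrt{g(x)g(y)}}\,.
\]
\end{lem}
\begin{proof}
Let $\cH^y$ be the operator with a Dirichlet condition at the single vertex $y\in\T$. Put $f=(\cH^y-z)^{-1}\delta_x$ and $t=f(x)$. As in \eqref{e:ward}, $\eta\|f\|^2=\Im t>0$.

Since $\T$ is a tree, $f$ is supported in the branch at $y$ which contains $x$. Hence
\[
(\cH-z)f=\delta_x+a_{xy}t\,\delta_y\,.
\]
Indeed, in the quantum case the only nonzero outgoing derivative of $f$ at $y$ is $t/S_z(L_{xy})$. It follows that $\sqrt\eta f=U_x+a_{xy}t\,U_y$, and this vector has norm at most $\sqrt{|t|}$. Projecting it orthogonally to $U_y$, and then orthogonally to $U_x$, gives
\[
\sqrt{g(x)}\,\sin\vartheta\le\sqrt{|t|}\,,\qquad |a_{xy}t|\sqrt{g(y)}\,\sin\vartheta\le\sqrt{|t|}\,.
\]
The product of these inequalities is the claim.
\end{proof}

For $x\sim y$ in $\T$, cut the edge $\{x,y\}$ at its midpoint. Let $P_{xy}$ be multiplication by the indicator function of the half which contains $y$. Then $P_{xy}+P_{yx}=1$, and for fixed $x$ the projections $(P_{xy})_{y\sim x}$ are mutually orthogonal. Define
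\[
r(x,y)=\|P_{xy}\hat u_x\|^2\,.
\]
This number is invariant under deck transformations, so \emph{$r$ is a function on the oriented edges of $G$}. Clearly
\begin{equation}\label{e:supply}
\sum_{y\sim x}r(x,y)\le1\,.
\end{equation}
We shall need two inequalities in the opposite direction.

\begin{lem}\label{lem:demand}
\begin{enumerate}[\rm (i)]
\item If $x\sim y$, then
\[
r(x,y)+r(y,x)\ge1-\big(|a_{xy}|^2g(x)g(y)\big)^{-1/4}\,.
\]
\item Let $\mathcal N$ be a set of neighbours of $w\in\T$ and let $x_0\in\mathcal N$. Let $\sigma$ be the distance from $\hat u_{x_0}$ to the span of $\{u_x:x\in\mathcal N\setminus\{x_0\}\}$. Then
\[
\sum_{x\in\mathcal N}r(x,w)\ge1-2\sigma\,.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\Pi_x,\Pi_y$ be the orthogonal projections onto the lines spanned by $u_x,u_y$. Then
\[
r(x,y)+r(y,x)=1+\tr\big(P_{xy}(\Pi_x-\Pi_y)\big)\,.
\]
The operator $\Pi_x-\Pi_y$ has rank at most two, with eigenvalues $\pm\sin\vartheta$ on its range. So the trace is at least $-\sin\vartheta$, and Lemma~\ref{lem:angle} applies.

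(ii) For $x\in\mathcal N$, let $f_x$ be the unit vector in the direction of $P_{wx}\hat u_x$, or $f_x=0$ if $P_{wx}\hat u_x=0$. The $f_x$ are mutually orthogonal, and
\[
1-r(x,w)=\|P_{wx}\hat u_x\|^2=|\langle f_x,\hat u_x\rangle|^2\,.
\]
Let $\Pi$ be the orthogonal projection onto the span in the statement. For $x\ne x_0$ we have $|\langle f_x,\hat u_x\rangle|\le\|\Pi f_x\|$. For $x_0$ we have $|\langle f_{x_0},\hat u_{x_0}\rangle|\le\|\Pi f_{x_0}\|+\sigma$. Since the inner product and $\|\Pi f_{x_0}\|$ are at most $1$ in modulus, this gives $|\langle f_{x_0},\hat u_{x_0}\rangle|^2\le\|\Pi f_{x_0}\|^2+2\sigma$. Therefore
\[
\sum_{x\in\mathcal N}\big(1-r(x,w)\big)\le\sum_{x\in\mathcal N}\|\Pi f_x\|^2+2\sigma\le\tr\Pi+2\sigma\le|\mathcal N|-1+2\sigma\,.\qedhere
\]
\end{proof}

\section{AC spectrum for arbitrary lifted data}\label{sec:det}

We now prove Theorem~\ref{thm:det}. From here on, all counting takes place in the base graph $G$.

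We say that $\kappa\ge1$ \emph{controls} a set $Y\subseteq V$ at $z$ if, for all $w\in Y$ and $x\sim w$,
\[
\kappa^{-1}\le|a_{wx}|\le\kappa\,,\qquad|v_w|\le\kappa\,,\qquad\|\varphi_w\|\le\kappa\,.
\]
Given $\kappa$ and an integer $s\ge1$, we put
\begin{equation}\label{e:Lambda}
\Lambda=\big(8s(D+1)\kappa^2\big)^2\,.
\end{equation}

\subsection{Large values of the Green's function spread}

\begin{prp}\label{prp:spread}
Let $A\subseteq V$ be finite and let $\kappa$ control $B(A,2)$. Suppose that $g\ge M$ on $A$, where $M\ge\Lambda^2$, and put
\[
A'=\{x\in B(A,2):g(x)\ge M/\Lambda\}\,.
\]
Then
\begin{equation}\label{e:spread}
|A'|\ge\sum_{x\in A'}\sum_{y\sim x}r(x,y)\ge\Big(1-\frac1{4s}\Big)\big(e(A)+|\partial A|\big)\,.
\end{equation}
\end{prp}
\begin{proof}
The first inequality is \eqref{e:supply}. Put $m=M/\Lambda\ge\Lambda$. If $\{x,y\}$ is an edge inside $A'$, Lemma~\ref{lem:demand}(i) gives
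\begin{equation}\label{e:edge}
r(x,y)+r(y,x)\ge1-\sqrt{\kappa/m}\ge1-\frac1{4s}\,.
\end{equation}

Next, let $w\in\partial A\setminus A'$, and let $\mathcal N$ be the set of its neighbours in $A'$. This set contains some $x_0\in A$. All neighbours of $w$ lie in $B(A,2)$, so $g<m$ at $w$ and at its neighbours outside $\mathcal N$. Lift $w$ and its neighbours to $\T$. By \eqref{e:star} and \eqref{e:ward},
\[
\Big\|\sum_{x\in\mathcal N}a_{wx}U_x\Big\|\le\kappa+\kappa\sqrt m+(D-1)\kappa\sqrt m\le(D+1)\kappa\sqrt m\,.
\]
On the other hand, $\|a_{wx_0}U_{x_0}\|\ge\sqrt M/\kappa$. So the distance $\sigma$ in Lemma~\ref{lem:demand}(ii) is at most $(D+1)\kappa^2\Lambda^{-1/2}=1/(8s)$, and
\begin{equation}\label{e:hub}
\sum_{x\in A',\ x\sim w}r(x,w)\ge1-\frac1{4s}\,.
\end{equation}

The oriented edges appearing in the various inequalities \eqref{e:edge} and \eqref{e:hub} are all distinct, and all start in $A'$. The double sum in \eqref{e:spread} is therefore at least
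\[
\Big(1-\frac1{4s}\Big)\big(e(A')+|\partial A\setminus A'|\big)\,.
\]
Finally $e(A')\ge e(A)+|\partial A\cap A'|$, since $A\subseteq A'$ and each vertex of $\partial A$ is joined to $A$.
\end{proof}

The proposition is useful when $e(A)+|\partial A|$ exceeds $|A|$. This may fail if many components of $A$ are small trees, so we show next how such components can be enlarged.

For a finite tree $F\subseteq V$, let $J_F(z)$ be the $F\times F$ matrix with diagonal entries $v_x$, entries $a_{xy}$ for $x\sim y$, and zeros elsewhere. The set $F$ lifts isomorphically to a subtree $\tilde F$ of $\T$, and every vertex of $\partial\tilde F$ projects into $\partial F$. If $J_F(z)c=0$ with $c\neq0$, then $\sum_{x\in\tilde F}c_x\varphi_x$ is an eigenfunction, with eigenvalue $z$, of the operator with Dirichlet conditions on $\partial\tilde F$. Hence $J_F(z)$ is invertible for nonreal $z$.

\begin{lem}\label{lem:exit}
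Let $F\subseteq V$ be a tree with $|F|\le s$. Suppose that $\kappa$ controls $F$ and that $\|J_F(z)^{-1}\|\le\kappa$. If $g\ge M\ge\Lambda$ at some point of $F$, then $g\ge M/\Lambda$ at some point of $\partial F$.
\end{lem}
\begin{proof}
Suppose that $g<M/\Lambda$ on $\partial F$. The identities \eqref{e:star} for $w\in\tilde F$ form a linear system for $(U_w)_{w\in\tilde F}$ with matrix $J_F(z)$. Each right-hand side has norm at most
\[
\kappa+D\kappa\sqrt{M/\Lambda}\le(D+1)\kappa\sqrt{M/\Lambda}\,.
\]
Thus $\|U_w\|\le s(D+1)\kappa^2\sqrt{M/\Lambda}=\sqrt M/8$ for all $w\in\tilde F$, which contradicts \eqref{e:ward}.
\end{proof}

\subsection{The gain from cycles}

With $\ell$ as in \textbf{(C1)}, we now fix
\begin{equation}\label{e:s}
s=2D\beta(2\ell)\,.
\end{equation}
Call a finite connected set \emph{thick} if it contains a cycle or has at least $s$ vertices.

\begin{lem}\label{lem:thick}
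Assume \emph{\textbf{(C1)}}. If $A$ is a finite union of thick sets, then
\[
e(A)+|\partial A|\ge\Big(1+\frac1s\Big)|A|\,.
\]
\end{lem}
\begin{proof}
Every component $F$ of $A$ is thick. Let $b(F)$ be the number of edges with exactly one end in $F$. The other end of such an edge lies in $\partial A$, so $|\partial A|\ge D^{-1}\sum_Fb(F)$. Let $h=e(F)-|F|+1$ be the dimension of the cycle space of $F$. It suffices to show that
\begin{equation}\label{e:comp}
h-1+\frac{b(F)}D\ge\frac{|F|}s\,.
\end{equation}

Choose a maximal family of points of $F$ at mutual distance more than $2\ell$ in $G$. It has $n\ge|F|/\beta(2\ell)$ members, so $n/D\ge2|F|/s$. The balls of radius $\ell$ around these points are disjoint. Suppose that $n_1$ of them lie in $F$. Then $h\ge2n_1$ by \textbf{(C1)}. Each of the others contains an edge leaving $F$, so $b(F)\ge n-n_1$.

If $h\ge1$, then $h-1\ge n_1$, and the left-hand side of \eqref{e:comp} is at least $n/D$. If $h=0$, then $n_1=0$ and $|F|\ge s$, so it is at least $2|F|/s-1\ge|F|/s$.
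\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Fix $x\in V$. By \textbf{(C2)} there is $k\ge1$ such that $Y=B(x,k(s+1))$ satisfies
\begin{equation}\label{e:k}
|Y|<\Big(1+\frac1{2s}\Big)^k\,.
\end{equation}
The number $k$ depends neither on the data nor on $z$. Let $\kappa=\kappa(z)$ be the smallest number which controls $Y$ and bounds $\|J_F(z)^{-1}\|$ for all trees $F\subseteq Y$ with $|F|<s$. We claim that
\begin{equation}\label{e:claim}
g(x)<\Lambda^{2k+1}\,.
\end{equation}

Suppose not. We construct sets $A_0,\dots,A_k$ such that
\[
A_j\subseteq B(x,j(s+1))\,,\qquad g\ge\Lambda^{2(k-j)+1}\text{ on }A_j\,,\qquad|A_j|\ge\Big(1+\frac1{2s}\Big)^j\,.
\]
Take $A_0=\{x\}$. Suppose that $A_j$ is given, with $j<k$, and put $M=\Lambda^{2(k-j)+1}\ge\Lambda^3$.

For $y\in A_j$, start with $F=\{y\}$. As long as $F$ is not thick, it is a tree with fewer than $s$ vertices, and it contains the point $y$ where $g\ge M$. By Lemma~\ref{lem:exit} we can then add to it a neighbouring vertex where $g\ge M/\Lambda$. The process ends with a thick subset of $B(y,s-1)$.

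Let $A$ be the union of these thick sets over $y\in A_j$. Then $A_j\subseteq A$, $B(A,2)\subseteq B(x,(j+1)(s+1))$, and $g\ge M/\Lambda\ge\Lambda^2$ on $A$. Apply Proposition~\ref{prp:spread} at level $M/\Lambda$ and let $A_{j+1}=A'$. We have $g\ge M/\Lambda^2$ on $A_{j+1}$, and by Lemma~\ref{lem:thick},
\[
|A_{j+1}|\ge\Big(1-\frac1{4s}\Big)\Big(1+\frac1s\Big)|A|\ge\Big(1+\frac1{2s}\Big)|A_j|\,.
\]
This completes the construction. Since $A_k\subseteq Y$ contradicts \eqref{e:k}, we have proved \eqref{e:claim}.

It remains to estimate $\kappa(z)$. Only finitely many functions $a_{wy}$, $v_w$ and $J_F^{-1}$ enter its definition. They are meromorphic in $z$, with real poles, and rational in the combinatorial case. Let $\fP_x$ be the set of all their poles. For bounded $z$, the numbers $|a_{wy}|^{-1}$ are bounded, and $\|\varphi_w\|\le C(1+\max_{y\sim w}|a_{wy}|)$. So on $I+\ii(0,1]$, $\kappa(z)$ is bounded by a constant times a power of $1+\dist(z,\fP_x)^{-1}$. Together with \eqref{e:claim}, this gives \eqref{e:main}.

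Since
\begin{equation}\label{e:poisson}
\mu_x([\lambda-\eta,\lambda+\eta])\le2\eta\,\Im G^{\lambda+\ii\eta}(x,x)\,,
\end{equation}
$\mu_x$ has a locally bounded density on $\R\setminus\fP_x$. By Lemma~\ref{lem:vertices}, the spectral projection of $\cH$ vanishes on every Lebesgue null Borel set which avoids the countable set $\sD\cup\bigcup_x\fP_x$. So there is no singular continuous spectrum. The last assertion of the theorem follows from Lemma~\ref{lem:nontrivial}.
\end{proof}

\section{Uniform bounds on regular trees}\label{sec:regular}

\subsection{A local criterion}

On a regular graph we always have $e(A)+|\partial A|\ge|A|$, and near equality forces $A$ to look like one colour class of a bipartite graph. We use this in place of Lemma~\ref{lem:thick}.

\begin{prp}\label{prp:regular}
Let $G$ be $D$-regular with $D\ge3$. Let $\ell,k\ge1$, define $s$ by \eqref{e:s}, and suppose that
\begin{equation}\label{e:k2}
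|B(x,3k)|<\Big(1+\frac1{2s}\Big)^k\,.
\end{equation}
Let $\kappa$ control $B(x,3k)$ at $z$, and call a vertex $w$ \emph{detuned} if $|v_w|\ge\kappa^{-1}$. Suppose that from each $y\in B(x,3k)$ there is a walk of even length at most $2\ell$ which ends at a neighbour of $y$ or at a detuned vertex. Then $g(x)<\Lambda^{2k+1}$.
\end{prp}
\begin{proof}
We first show that
\begin{equation}\label{e:gain}
e(A)+|\partial A|\ge\Big(1+\frac1s\Big)|A|
\end{equation}
whenever $A\subseteq B(x,3k)$ and every detuned vertex of $A$ has a neighbour in $A$.

Let $d_A(w)$ be the number of neighbours of $w$ in $A$. Since $D|A|=2e(A)+\sum_{w\in\partial A}d_A(w)$,
\[
e(A)+|\partial A|-|A|=\Big(1-\frac2D\Big)e(A)+\sum_{w\in\partial A}\Big(1-\frac{d_A(w)}D\Big)\,.
\]
Call a vertex a \emph{defect} if it lies in $A$ and has a neighbour in $A$, or lies in $\partial A$ and has a neighbour outside $A$. As $D\ge3$, the right-hand side is at least the number of defects divided by $2D$.

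Let $y\in A$, and let $y=y_0,y_1,\dots,y_{2j}$ be a walk as in the statement. If it contained no defect, its vertices would lie alternately in $A$ and in $\partial A$, so that $y_{2j}\in A$. But $y_{2j}$ is adjacent to $y$ or is detuned. In both cases it has a neighbour in $A$, and so it is a defect. Hence each point of $A$ is within distance $2\ell$ of a defect. There are therefore at least $|A|/\beta(2\ell)$ defects, which proves \eqref{e:gain}.

Now suppose that $g(x)\ge\Lambda^{2k+1}$. We repeat the construction of the sets $A_j$ from Section~\ref{sec:det}, this time with $A_j\subseteq B(x,3j)$. Given $A_j$ with $j<k$, put $M=\Lambda^{2(k-j)+1}$. For each detuned $y\in A_j$, Lemma~\ref{lem:exit} with $F=\{y\}$ gives a neighbour of $y$ where $g\ge M/\Lambda$. Adding these neighbours to $A_j$ produces a set $A\subseteq B(x,3j+1)$ to which \eqref{e:gain} applies. Proposition~\ref{prp:spread} then gives $A_{j+1}\subseteq B(x,3j+3)$, with $g\ge M/\Lambda^2$ on $A_{j+1}$ and $|A_{j+1}|\ge(1+\frac1{2s})|A_j|$. The set $A_k$ contradicts \eqref{e:k2}.
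\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
The ball $B(y,\ell)$ is not bipartite, so it contains an edge whose ends are at the same distance $j\le\ell$ from $y$. This gives a closed walk of length $2j+1$ from $y$, and thus a walk of length $2j$ from $y$ to one of its neighbours. Since $\beta(R)^{1/R}\to1$, a single $k$ satisfies \eqref{e:k2} for all $x$. By Proposition~\ref{prp:regular}, it only remains to find a uniform $\kappa$ which controls $V$.

In the combinatorial case, $\|\cH\|\le(D+1)K$. So $\Im G^z(x,x)\le1$ unless $|\Re z|\le(D+1)K+1$ and $\Im z\le1$. In that region we may take $\kappa=(D+2)K+2$.

In the quantum case, Gr\"onwall's inequality bounds $C_z$ and $S_z$ on all edges in terms of $K$ and $I$. Together with $|S_z(L_e)|\ge\delta$, this gives $\kappa=\kappa(D,K,I,\delta)$.
\end{proof}

\subsection{Examples}\label{sec:examples}

The following combinatorial examples show the role of the assumptions.

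\emph{Cycles are needed.} If $G=\Z$, then $\T=G$, and pure point or singular continuous spectrum is possible.

\emph{Exceptional energies occur.} Take $G=\Z^d$, unit weights, and $\alpha_n=b(-1)^{n_1+\dots+n_d}$ with $b>0$. If $\cA$ is the adjacency operator of $\T$, then $\cH^2=\cA^2+b^2$. At an even vertex,
\[
G^z(x,x)=(b+z)\langle\delta_x,(\cA^2+b^2-z^2)^{-1}\delta_x\rangle\,.
\]
The spectral density of $\cA$ is continuous and positive at $0$. So the density of $\mu_x$ diverges like $(\lambda-b)^{-1/2}$ as $\lambda\downarrow b$. Thus $\fP_x$ cannot be omitted from Theorem~\ref{thm:det}, nor the odd cycles from Theorem~\ref{thm:unif}.

\emph{Growth matters.} Consider the rooted tree in which the root has four children, the other vertices of even generation have three, and those of odd generation have one. Form $G$ by joining the children of each even vertex in a cycle. Then $G$ is $4$-regular and every vertex lies on a triangle. Give weight $2$ to the edge from each odd vertex to its child, weight $1$ to all other edges, and take $\alpha=0$. On one lift of the original rooted tree, let $\psi=(-1/2)^j$ in generation $2j$, and let $\psi=0$ elsewhere on $\T$. Then $\cH\psi=0$, and $\psi\in\ell^2(\T)$ because $\sum_j3^j4^{-j}<\infty$. So \eqref{e:unif} fails for this graph of exponential growth.

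\section{AC spectrum under strong disorder}\label{sec:random}

\subsection{Eigenvalues require coincidences}

The next statement extends part of Aomoto's description of eigenvalues \cite{Aom,BGM,BL} to infinite base graphs.

\begin{prp}\label{prp:eigen}
Assume \emph{\textbf{(C0)}}, \emph{\textbf{(C1)}} and \emph{\textbf{(C2)}}, and let $\lambda\notin\sD$ be an eigenvalue of $\cH$. Then there are two disjoint finite trees $F,F'\subseteq V$ with $\det J_F(\lambda)=\det J_{F'}(\lambda)=0$.
\end{prp}
\begin{proof}
Let $q_x=\chi_{\{\lambda\}}(\cH)\delta_x$, so that $q_x(x)=\|q_x\|^2=\mu_x(\{\lambda\})$. Put
\[
X=\{x\in V:\mu_x(\{\lambda\})>0\}\,.
\]
This set is nonempty by Lemma~\ref{lem:vertices}. Take $z=\lambda+\ii\eta$ and let $\eta\downarrow0$. By the spectral theorem, $-\ii\eta u_x\to q_x$ in norm and $\eta g(x)\to\mu_x(\{\lambda\})$. For $x\in X$ we thus have
\[
\sum_{y\sim x}r(x,y)\longrightarrow\rho(x):=\sum_{y\sim x}\frac{\|P_{xy}q_x\|^2}{\|q_x\|^2}<1\,.
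\]
The inequality is strict because $q_x(x)\neq0$ and, in the quantum case, $q_x$ is continuous.

Let $A\subseteq X$ be finite and nonempty. Since $\lambda\notin\sD$, a fixed $\kappa$ controls $B(A,2)$ for small $\eta$. Apply Proposition~\ref{prp:spread} with $M=\min_Ag$, which is of order $1/\eta$, and with an arbitrary value of its parameter $s$. For small $\eta$ the set $A'$ lies in $X$, because $g=o(1/\eta)$ at each vertex outside $X$. Letting $\eta\downarrow0$, and then sending that parameter to infinity, we obtain
\begin{equation}\label{e:exact}
\sum_{x\in X\cap B(A,2)}\rho(x)\ge e(A)+|\partial A|\,.
\end{equation}

In the same limit, \eqref{e:star} becomes $v_wq_w+\sum_{x\sim w}a_{wx}q_x=0$, with coefficients evaluated at $\lambda$. Hence $\det J_F(\lambda)=0$ for every component $F$ of $X$ which is a finite tree. It suffices to show that there are at least two such components.

Suppose first that $X$ is finite. Then \eqref{e:exact} with $A=X$ gives $|X|-e(X)>|\partial X|$. By \textbf{(C1)} this rules out $X=V$, so $|X|-e(X)\ge2$. A component $F$ contributes $1$ to $|X|-e(X)$ if it is a tree, and at most $0$ otherwise. This proves the claim for finite $X$.

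Now suppose that $X$ is infinite and has at most one finite tree component $F_0$. Put $F_0=\emptyset$ if there is none. Fix a vertex $o$, let $n(R)=|X\cap B(o,R)|$, and let $s$ be as in \eqref{e:s}. Every point of $X\setminus F_0$ lies in a thick subset of $X$ with at most $s$ vertices. Let $A$ be the union of such sets, one for each point of $(X\setminus F_0)\cap B(o,R)$. By \eqref{e:exact} and Lemma~\ref{lem:thick},
\[
n(R+s+1)\ge\Big(1+\frac1s\Big)\big(n(R)-|F_0|\big)\,.
\]
Since $n(R)\to\infty$, it follows that $n(R)$ grows exponentially. This contradicts \textbf{(C2)}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By Theorem~\ref{thm:det}, we only have to exclude eigenvalues outside $\sD$. Fix disjoint finite trees $F,F'$ and condition on $(\alpha_x)_{x\in F'}$. The function $\det J_{F'}$ is meromorphic and not identically zero, so it has countably many zeros $\lambda\notin\sD$.

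For each of them, $\det J_F(\lambda)$ is a polynomial in $(\alpha_x)_{x\in F}$. It has degree one in each variable, and the coefficient of $\prod_{x\in F}\alpha_x$ is $1$. By induction on $|F|$, such a polynomial in independent atomless variables is almost surely nonzero. So the two determinants almost surely have no common zero outside $\sD$. There are countably many pairs $F,F'$, and Proposition~\ref{prp:eigen} concludes the proof.
\end{proof}

\subsection{The Bethe lattice}

\begin{proof}[Proof of Theorem~\ref{thm:bethe}]
We use Proposition~\ref{prp:regular} with $D=2d$. Let $I$ be a bounded interval containing the spectrum. Observe that if $|\alpha_w-\alpha_{w'}|\ge2\delta$, then for every $z$ at least one of $|v_w|,|v_{w'}|$ is at least $\delta$. Choose $\kappa\ge1/\delta$ which controls $\Z^d$ for all $z\in I+\ii(0,1]$. The hypothesis on walks then holds at $y$, for all these $z$, provided that
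\begin{equation}\label{e:osc}
\max_{\|n\|_1\le\ell}\alpha_{y+2n}-\min_{\|n\|_1\le\ell}\alpha_{y+2n}\ge2\delta\,.
\end{equation}

(i) Doubling is a continuous surjection of the torus, so $2\omega_1,\dots,2\omega_d$ also generate a dense subgroup. Let $\delta=(\max f-\min f)/4$. By compactness and the uniform continuity of $f$, there is $\ell$ such that \eqref{e:osc} holds for all $y$ and all $\theta$. Since $\Z^d$ has polynomial growth, \eqref{e:k2} holds for some $k$. Thus $\Im G^z(x,x)$ is bounded uniformly in $x$, $\theta$ and $z\in I+\ii(0,1]$. The claim follows from \eqref{e:poisson}.

(ii) Choose $a\in\R$ and $\delta>0$ such that both events $\{\alpha_0\le a-\delta\}$ and $\{\alpha_0\ge a+\delta\}$ have positive probability. For a given $y$, \eqref{e:osc} fails with probability at most $2\ee^{-c\ell}$, for some $c>0$. Fix $x$ and take $\ell=\lceil(\log k)^2\rceil$. By the Borel--Cantelli lemma, almost surely \eqref{e:osc} holds throughout $B(x,3k)$ for all large $k$.

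For this choice of $\ell$ we have $s=O((\log k)^{2d})$, while $|B(x,3k)|=O(k^d)$. So \eqref{e:k2} also holds for large $k$. Therefore $\Im G^z(x,x)$ is almost surely bounded on $I+\ii(0,1]$. We conclude by \eqref{e:poisson}, since there are countably many vertices.
\end{proof}

\appendix

\section{Proofs of two spectral facts}

For a bounded Borel set $\Delta$, we write $\chi_\Delta(\cH)\delta_x$ for the vector representing the bounded functional $f\mapsto(\chi_\Delta(\cH)f)(x)$. Its squared norm is $\mu_x(\Delta)$.

\begin{lem}\label{lem:vertices}
Let $\Delta\subset\R\setminus\sD$ be a Borel set with $\mu_x(\Delta)=0$ for all vertices $x$. Then $\chi_\Delta(\cH)=0$.
\end{lem}
\begin{proof}
This is clear in the combinatorial case. In the quantum case we may assume that $\Delta$ is bounded. Put $Q=\chi_\Delta(\cH)$. Every $f$ in the range of $Q$ belongs to the domain of $\cH$ and vanishes at all vertices.

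Let $h$ be a Dirichlet eigenfunction of a single edge, extended by zero, with eigenvalue $\lambda\in\sD$. Integration by parts gives $\langle h,\cH f\rangle=\lambda\langle h,f\rangle$ for all such $f$. Hence $\cH Qh=\lambda Qh$, and $Qh=0$ because $\lambda\notin\Delta$. These functions $h$ span a dense subspace of $L^2(\cT)$.
\end{proof}

\begin{lem}\label{lem:nontrivial}
If $G$ contains a cycle, then $\mu_x$ is not carried by a set without accumulation points.
\end{lem}
\begin{proof}
The tree $\T$ and the deck group are infinite. In the combinatorial case such a measure would have finite support. We would then have $p(\cH)\delta_x=0$ for a monic polynomial $p$, of degree $n$ say. But at a vertex at distance $n$ from $x$, the value of $p(\cH)\delta_x$ is a product of weights, which is not zero.

In the quantum case such a measure would have a smallest atom $\lambda_0$. The semigroup $\ee^{-t\cH}$ preserves positivity, since replacing $f$ by $|f|$ does not increase the quadratic form. Hence
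\[
\psi=\chi_{\{\lambda_0\}}(\cH)\delta_x=\lim_{t\to\infty}\ee^{-t(\cH-\lambda_0)}\delta_x
\]
is a nonzero, nonnegative eigenfunction.

Any such eigenfunction is strictly positive. Indeed, at a zero all its outgoing derivatives are nonnegative and add up to zero. So it vanishes on the adjacent edges, and by connectedness everywhere.

The Schur test with $\psi$ now gives $\|\ee^{-\cH}\|\le\ee^{-\lambda_0}$, so $\lambda_0=\inf\sigma(\cH)$. If $f$ is a real eigenfunction for $\lambda_0$, then $|f|$ also minimizes the form, so $f$ has no zeros. Two such functions cannot be orthogonal, and $\lambda_0$ is therefore simple. It follows that every deck transformation fixes $\psi$. This is impossible for a nonzero function in $L^2(\cT)$, because the deck group is infinite and acts freely.
\end{proof}

\end{document}
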